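# The dual of a split symmetric space

Claude

*Autonomous unpublished manuscript*

**Abstract.** Split symmetric spaces have spherical roots of type $N$, and so fall outside the existing conjectures of relative Langlands duality. We compute the Plancherel algebra of each of them. Its spectrum is a product of two covers of nilpotent orbit closures; in the simply laced case, both orbits are the model orbit of the dual group. We deduce a formula for unramified local periods, and a derived Satake equivalence for the category generated by the basic sheaf.

Let $G$ be a simple adjoint group over $\mathbb C$ of rank $r\ge2$, and let $\check G$ be its dual group. An involution $\theta$ of $G$ gives an eigenspace decomposition $\mathfrak g=\mathfrak k\oplus\mathfrak p$ and a symmetric space $X=K\backslash G$, where $K=(G^\theta)^\circ$. The space is *split* if $\mathfrak p$ contains a Cartan subalgebra of $\mathfrak g$. There is one such space for each $G$, the first family being $\mathrm{PSO}_n\backslash\mathrm{PGL}_n$.

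In [Les1], Leslie described the regular stabilizers of quasi-split symmetric spaces, with the aim of stabilizing and comparing their relative trace formulae. This program has since produced fundamental lemmas [Les2, HL] and a general theory of endoscopic symmetric varieties [Les3], whose data live on the dual side. According to Ben-Zvi, Sakellaridis and Venkatesh [BZSV], the object governing $X$ on that side is a Hamiltonian $\check G$-variety $M$. Functions on $M$ should give the $L$-value occurring in the periods of $X$, and coherent sheaves on $M$ should describe unramified sheaves on the loop space of $X$.

These conjectures exclude spherical roots of type $N$, which every split space of rank at least two possesses. The problem of extending them to such spaces is raised in [Les3]. There is a natural candidate for the dual in any case, namely $M=\operatorname{Spec}A$, where $A$ is the *Plancherel algebra* of $X$ (see §1.1). In this paper we compute it for every split $X$.

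### 0.1. A product of two nilpotent covers

For a nilpotent orbit $\mathbb O$ in a semisimple Lie algebra, let $\widetilde{\mathbb O}$ be its universal cover and put $\mathcal M(\mathbb O)=\operatorname{Spec}\mathbb C[\widetilde{\mathbb O}]$. This Poisson variety is finite over $\overline{\mathbb O}$. We grade it so that linear functions on the Lie algebra have degree two.

**Theorem 0.1.** *Let $X$ be split. There is an isomorphism of graded Hamiltonian $\check G$-varieties*
$$M\cong\mathcal M(\mathbb O_1)\times\mathcal M(\mathbb O_2),$$
*where $\mathbb O_i\subset\mathfrak s_i$ is given by the following table, and $\check G$ acts diagonally through the standard inclusions $\check{\mathfrak g}\subset\mathfrak s_i$.*

| Type of $G$ | $\mathfrak s_1$ | $\mathbb O_1$ | $\mathfrak s_2$ | $\mathbb O_2$ |
|---|---|---|---|---|
| $A,D,E$ | $\check{\mathfrak g}$ | model | $\check{\mathfrak g}$ | model |
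| $B_n$, $n\ge3$ | $\mathfrak{sl}_{2n}$ | $(2^n)$ | $\mathfrak{sp}_{2n}$ | minimal |
| $C_n$, $n\ge2$ | $\mathfrak{so}_{2n+3}$ | largest with $x^2=0$ | $\mathfrak{so}_{2n+1}$ | largest with $x^2=0$ |
| $F_4$ | $\mathfrak e_6$ | $3A_1$ | $\mathfrak f_4$ | minimal |
| $G_2$ | $\mathfrak{so}_7$ | minimal | $\mathfrak{so}_7$ | minimal |

The *model orbit* is the largest spherical nilpotent orbit [Pan]. It is the largest square-zero orbit in type $A$, the largest orbit of the form $(3,2^{2k},1^l)$ in type $D$, and $3A_1,4A_1,4A_1$ in types $E_6,E_7,E_8$.

For example, if $n$ is odd, the dual of $\mathrm{SO}_n\backslash\mathrm{PGL}_n$ is the variety of pairs of matrices with $x^2=y^2=0$, and the moment map is $x+y$. The known dual $\mathbb C^2\times\mathbb C^2$ of $\mathbb G_m\backslash\mathrm{PGL}_2$ has the same shape. In higher rank $M$ is singular, so it is not hyperspherical.

The key point of the proof is that $M$ has hidden symmetries. A long noncompact root gives functions of degree two on $M$ beyond the moment map. An intersection number on the affine Grassmannian forces the Lie algebra of degree-two functions to be semisimple, and the corresponding group has an open orbit on $M$.

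*Remark 0.2.* The dual has been computed for several symmetric spaces without roots of type $N$, including groups [BF], the other spaces of splitting rank [CMNO, CO], and $\mathrm{GL}_p\times\mathrm{GL}_q\backslash\mathrm{GL}_{p+q}$ [CDMN]. For any connected reductive $K\subset G$, Ginzburg [Gin] describes $M$ as the affine closure of a variety built from regular centralizers, and proves that it is normal. This is the closest earlier result, and we use the normality. We know of no earlier explicit description of $M$ for the spaces in Theorem 0.1. The idea that monopole operators of degree two enlarge the symmetry group comes from Gaiotto and Witten [GW].

### 0.2. Applications

Let $F$ be a non-archimedean local field with ring of integers $\mathfrak o$ and residue field of order $q$. Take split models $K\subset G$ over $\mathfrak o$, and give $K(\mathfrak o)$ volume one. Let $\pi$ be a tempered unramified representation of $G(F)$, with Satake parameter $t_\pi$ and zonal spherical function $\varphi_\pi$. Put
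$$L(\pi,\mathbb O_i)=\sum_{n\ge0}\operatorname{tr}\big(t_\pi\mid\mathbb C[\widetilde{\mathbb O}_i]_n\big)\,q^{-n/2}.$$
For a split group $H$ whose basic invariants have degrees $d_j$, put $\zeta_H=\prod_j(1-q^{-d_j})^{-1}$.

**Theorem 0.3.** *The following integral converges absolutely, and*
$$\int_{K(F)}\varphi_\pi(k)\,dk=\frac{\zeta_G}{\zeta_K}\cdot\frac{L(\pi,\mathbb O_1)\,L(\pi,\mathbb O_2)}{L(1,\pi,\mathrm{Ad})}.$$

This is the unramified local factor required for a formula of Ichino–Ikeda type for $X$. In the simply laced case the numerator is a square, which takes the place of $L(\frac12,\pi)^2$ in Waldspurger's formula. The square is in keeping with Jacquet's proposal [Jac] to compare orthogonal periods with products of two metaplectic Whittaker coefficients.

For the second application, let $G_{sc}$ be the simply connected cover of $G$, let $X_{sc}=G_{sc}^\theta\backslash G_{sc}$, and let $Z$ be the center of $\check G$. Consider $G_{sc}[[t]]$-equivariant constructible complexes on $X_{sc}((t))$. Let $\mathcal D$ be the thick subcategory generated, under the Hecke action, by the constant sheaf $\delta$ on $X_{sc}[[t]]$.

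**Theorem 0.4.** *The category $\mathcal D$ is equivalent to the category of $\check G/Z$-equivariant perfect dg modules over*
$$\big(\mathbb C[\widetilde{\mathbb O}_1]\otimes\mathbb C[\widetilde{\mathbb O}_2]\big)^{Z},$$
*regarded as a dg algebra with zero differential. The Hecke operator attached to a representation $V$ corresponds to tensoring with $V$.*

By [CN], $\mathcal D$ is also a subcategory of the Satake category of the split real form of $G_{sc}$.

*Remark 0.5.* The full equivariant category is larger than $\mathcal D$, and we do not describe it. We also do not treat the non-split symmetric spaces having roots of type $N$.

The paper is organized as follows. Section 1 collects general facts about $A$, and Section 2 determines its part of degree two. In Section 3 we identify the Lie algebra structure on this part and show that $M$ is a nilpotent cover. Section 4 identifies the cover and the orbit. The applications are proved in Section 5.

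### 0.3. Notation

Fix a maximal torus $T_K\subset K$, of dimension $r_K$. Then $T=Z_G(T_K)$ is a maximal torus of $G$. We write $\Lambda_K\subset\Lambda$ for the cocharacter lattices, $Q^\vee\subset\Lambda$ for the coroot lattice, and $W_K,W$ for the Weyl groups. The kernel $\check T'$ of $\check T\to\check T_K$ is a torus, since $\Lambda/\Lambda_K$ is torsion-free.

For $\mu\in\Lambda$, let $\mu^+$ be its dominant conjugate and $V_\mu$ the irreducible $\check G$-module with extremal weight $\mu$. For $\mu\in\Lambda_K$, put $K_\mu=Z_K(\mu)$. The set of $K$-dominant cocharacters is $\Lambda_K^+$. We identify semisimple Lie algebras with their duals, and refer to [CM] for tables of nilpotent orbits.

## 1. Preliminaries

### 1.1. The Plancherel algebra

Let $i:\mathrm{Gr}_K\to\mathrm{Gr}_G$ be the closed embedding of affine Grassmannians, and let $S_V$ be the perverse sheaf on $\mathrm{Gr}_G$ attached to a representation $V$ of $\check G$. Put
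$$A(V)=H^*_{K[[t]]}(\mathrm{Gr}_K,i^!S_V).$$
Convolution gives maps $A(V)\otimes A(V')\to A(V\otimes V')$. The Plancherel algebra is the graded $\check G$-algebra $A$ with $(A\otimes V)^{\check G}=A(V)$. An element of $A(V)$ is an equivariant map $M\to V$, and we often identify it with the submodule of $A$ spanned by its coordinates. The ring of invariants is
$$R=A^{\check G}=H^*_K(\mathrm{pt})=\mathbb C[\mathfrak t_K]^{W_K}.$$
Put $\mathfrak c=\operatorname{Spec}R$. We use the following known facts, with the usual sign convention for the commutativity constraint of the Satake category.

**Proposition 1.1.**

1. *([BF, BFN], [BZSV, §8.1].) The algebra $A$ is commutative. Its deformation by loop rotation gives it a Poisson bracket of degree $-2$. The action of $\check G$ is Hamiltonian, with a moment map $\Phi$ of degree two.*
2. *([Gin].) The algebra $A$ is a normal domain.*
3. *([BF, BFM].) The preimage under $\Phi$ of a Kostant slice is $\operatorname{Spec}H_*^K(\mathrm{Gr}_K)$, the regular centralizer group scheme of $\check K$. In particular, it is smooth and surjective over $\mathfrak c$.*

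For (3), recall that $A$ corresponds under [BF] to the direct image of the dualizing complex of $\mathrm{Gr}_K$, and that restriction to the Kostant slice corresponds to equivariant cohomology.

The connected components of $\mathrm{Gr}_K$ give a second grading of $A$, by $\pi_1(K)$. It is compatible with the product and the bracket.

### 1.2. The graded character

For $\mu\in\Lambda_K\otimes\mathbb R$, put
$$\Delta(\mu)=\frac12\sum_{\chi\in\mathrm{wt}(\mathfrak p)}|\chi(\mu)|-\frac12\sum_{\chi\in\mathrm{wt}(\mathfrak k)}|\chi(\mu)|,$$
where weights of $T_K$ are counted with multiplicity. For $K$-dominant $\mu$ this equals $\langle2\rho,\mu^+\rangle-2\langle2\rho_K,\mu\rangle$.

Let $m_\lambda^\nu(u)$ be Lusztig's $q$-analogue of weight multiplicity [Lus]. For dominant $\lambda,\nu$, it vanishes unless $\nu\le\lambda$. In that case it is monic of degree $\mathrm{ht}(\lambda-\nu)$, and has no constant term if $\nu\ne\lambda$. Its definition amounts to the identity
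$$\sum_\lambda m_\lambda^\nu(u)\,\mathrm{ch}\,V_\lambda=\sum_{w\in W}w\Big(e^\nu\prod_{\alpha>0}\frac1{(1-e^{-\alpha})(1-ue^{\alpha})}\Big),\tag{1}$$
where $\alpha$ runs over the positive roots of $\check G$. For $\nu=0$, this is the graded character of the functions on the nilpotent cone of $\check{\mathfrak g}$.

The next lemma is an instance of the monopole formula of [CHZ]. Let $P_H(v)$ denote the Poincaré series of $H_H^*(\mathrm{pt})$.

**Lemma 1.2.** *The $R$-module $A(V_\lambda)$ is free, with Poincaré series*
$$\sum_{\mu\in\Lambda_K^+}v^{\Delta(\mu)}\,m_\lambda^{\mu^+}(v^2)\,P_{K_\mu}(v).\tag{2}$$
*The term indexed by $\mu$ lies in the $\pi_1(K)$-degree of $\mu$.*

*Proof.* Filter by the $K[[t]]$-orbits in $\mathrm{Gr}_K$. By [Lus, Kat], the costalk of $S_{V_\lambda}$ at $t^\mu$ has Poincaré polynomial $v^{\langle2\rho,\mu^+\rangle}m_\lambda^{\mu^+}(v^2)$. The orbit of $t^\mu$ is smooth of dimension $\langle2\rho_K,\mu\rangle$, and its stabilizer has reductive quotient $K_\mu$. So this orbit contributes a free $R$-module with the stated series. All contributions have the parity of $\langle2\rho,\lambda\rangle$, and hence the connecting maps vanish. ∎

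### 1.3. Localization

Put $k=\mathbb C(\mathfrak t_K)$. The $T_K$-fixed points of $\mathrm{Gr}_G$ are the points $t^\lambda$ with $\lambda\in\Lambda$, and $t^\lambda$ lies in $\mathrm{Gr}_K$ exactly when $\lambda\in\Lambda_K$. By the localization theorem,
$$A(V)\subset A(V)\otimes_Rk=\bigoplus_{\mu\in\Lambda_K}A(V)_\mu,$$
where $A(V)_\mu$ is the localized cohomology with supports in $t^\mu$. The *support* of $a\in A(V)$ is the $W_K$-stable set of those $\mu$ with $a_\mu\ne0$. If the leading term of $a$ in the filtration above is indexed by $\mu$, then $\mu$ lies in the support of $a$.

**Lemma 1.3.**

1. *The geometric generic fiber of $M\to\mathfrak c$ is $\check G/\check T'$. Hence $(\operatorname{Frac}A)^{\check G}=\operatorname{Frac}R$, and $\operatorname{Frac}A$ is a finitely generated field of transcendence degree*
$$d=\dim\check{\mathfrak g}-r+2r_K.$$
2. *For $f\in\operatorname{Frac}R$ and $a\in A(V)$, we have $\{f,a\}_\mu=(\partial_\mu f)\,a_\mu$, up to a universal sign. In particular, if $\{f,a\}=0$ and the support of $a$ spans $\mathfrak t_K$, then $f$ is constant.*

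*Proof.* Forgetting supports is compatible with convolution, and embeds $A(V)\otimes_Rk$ in the localization of $H^*_{T_K}(\mathrm{Gr}_G,S_V)$. The latter is a fiber functor in $V$ [YZ]. Its decomposition by the fixed points $t^\lambda$ is compatible with tensor products, and the term indexed by $\lambda$ has the dimension of the $\lambda$-weight space of $V$. Over $\bar k$, this is therefore the weight decomposition for a maximal torus of $\check G$. The terms with $\lambda\in\Lambda_K$ make up the $\check T'$-invariants. Thus $A\otimes_R\bar k=\bar k[\check G/\check T']$, which proves (1).

With loop rotation, the left and right actions of $f\in R$ on classes supported at $t^\mu$ are multiplication by $f(s)$ and by $f(s\pm\hbar\mu)$. Dividing the difference by $\hbar$ gives (2) for $f\in R$. The Leibniz rule extends it to $\operatorname{Frac}R$. ∎

## 2. Functions of degree two

In this section, we show that $A$ is positively graded and determine the $\check G$-module
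$$\mathfrak s=(A_2)^Z.$$
It is a Lie algebra under the Poisson bracket, and it contains $\check{\mathfrak g}$ through the moment map.

Write $\mu=\sum a_ie_i+\sum b_jf_j$ in the standard coordinates of the one or two factors of $\mathfrak k$ listed below. Define the *parity* of $\mu\in\Lambda_K\cap Q^\vee$ to be that of $\sum a_i$ in types $A,C$, and that of $\sum b_j$ in types $B,D$. In the exceptional types, the coordinates of such a $\mu$ are either all integers or all in $\frac12+\mathbb Z$, and we call $\mu$ even or odd accordingly.

The coroots of $K$ are even. So the parity extends to a character $\pi_1(K)\to\mathbb C^\times$, which defines a $\check G$-equivariant Poisson automorphism $\varepsilon$ of $A$. In type $B$ we take the extension $(-1)^{\sum b_j}$.

**Lemma 2.1.** *We have $\Delta(\mu)>0$ for every nonzero $\mu\in\Lambda_K\otimes\mathbb R$. The elements of $\Lambda_K^+\cap Q^\vee$ with $\Delta(\mu)=2$ are the following.*

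| $G$ | $\mathfrak k$ | odd | even |
|---|---|---|---|
| $A_{n-1}$ | $\mathfrak{so}_n$ | $e_1$ | none |
| $D_n$ | $\mathfrak{so}_n\times\mathfrak{so}_n$ | $e_1+f_1$ | none |
| $E_6,E_7,E_8$ | $\mathfrak{sp}_8,\ \mathfrak{sl}_8,\ \mathfrak{so}_{16}$ | the one with all $a_i=\pm\frac12$ | none |
| $B_n$ | $\mathfrak{so}_{n+1}\times\mathfrak{so}_n$ | $e_1+f_1$ | $2e_1$ |
| $C_n$ | $\mathfrak{gl}_n$ | $e_1,\ -e_n$ | $e_1-e_n$ |
| $F_4$ | $\mathfrak{sp}_6\times\mathfrak{sl}_2$ | $(\frac12,\frac12,\frac12;\frac12)$ | $(1,1,0;0)$ |
| $G_2$ | $\mathfrak{sl}_2\times\mathfrak{sl}_2$ | $(\frac12;\frac12),\ (\frac32;\frac12)$ | $(1;0)$ |

*Proof.* We use the identities
$$|x+y|+|x-y|=2\max(|x|,|y|),\qquad|x+y|-|x-y|=2\operatorname{sgn}(xy)\min(|x|,|y|).$$

*Classical types.* In type $A$, all nonzero weights cancel except the weights $\pm2a_i$ of $\mathfrak p$. So $\Delta=2\sum|a_i|$.

In types $B$ and $D$, the module $\mathfrak p$ is the tensor product of the two standard modules. Put $p(x)=\#\{i:|a_i|>x\}$ and $p'(x)=\#\{j:|b_j|>x\}$. In type $C$, the weights of $\mathfrak p$ are $\pm(a_i+a_j)$ for $i\le j$, and we put $p(x)=\#\{i:a_i>x\}$ and $p'(x)=\#\{i:a_i<-x\}$. Counting the pairs whose maximum or minimum exceeds $x$ gives
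$$\Delta=\int_0^\infty\big((p-p')^2+p+p'\big)\,dx\quad(C,D),\qquad\Delta=\int_0^\infty\big((p-p')^2+2p'\big)\,dx\quad(B).$$
The lattice $\Lambda_K\cap Q^\vee$ consists of all integer vectors in types $A,C$, and of those with even sum in types $B,D$. The claims follow. We note for later that in type $B$, the only $\mu\in\Lambda_K^+$ with $\Delta(\mu)=1$ is $e_1$.

*Type $E$.* We claim that
$$\Delta\ge4\max_i|a_i|.\tag{3}$$
We may take $\mu$ to be $K$-dominant. In type $E_6$, the nonzero weights of $\mathfrak p$ are $\pm a_1\pm a_2\pm a_3\pm a_4$ and $\pm a_i\pm a_j$. Hence
$$\Delta=\sum|a_1\pm a_2\pm a_3\pm a_4|-2\sum a_i.$$
Bound $|a_1-a_2-a_3-a_4|$ below by $a_2+a_3+a_4-a_1$, and remove the other seven absolute value signs. This gives $\Delta\ge4a_1$.

In types $E_7,E_8$, the module $\mathfrak p$ is $\wedge^4\mathbb C^8$ or a half-spin module. Consider the weights
$$\rho'=(9,5,3,1,-1,-3,-5,-7),\qquad\rho'=(16,12,10,8,6,4,2,0),$$
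the first taken modulo $(1,\dots,1)$. In both cases $\rho'-2\rho_K$ is the linear form $2a_1$. The weight $\rho'$ pairs to a nonzero even integer with each root of $\mathfrak k$, and to an odd integer with each weight of $\mathfrak p$. Its square length, $399/2$ or $620$, is that of $\rho$. A regular integral weight of this length is $W$-conjugate to $\rho$. Thus $\Delta\ge\langle2\rho'-4\rho_K,\mu\rangle=4a_1$. Together with $\Delta(-\mu)=\Delta(\mu)$, this proves (3).

By (3), only the listed element can have $\Delta=2$. That it does is checked at the start of §3.1.

*Type $F_4$.* The weights of $\mathfrak p$ are $\pm a_1\pm a_2\pm a_3\pm b$ and $\pm a_i\pm b$. For dominant $\mu$, the inequality for $E_6$ gives
$$\Delta=\Delta_{E_6}(a_1,a_2,a_3,b)+2\sum_i\max(a_i,b)-4a_1-2a_2\ \ge\ 2\max(a_1,b)+2\max(a_3,b).$$
This leaves the two listed elements, where $\Delta=2$, and $(1,0,0;0)$, where $\Delta=4$.

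*Type $G_2$.* The weights of $\mathfrak p$ are $\pm a\pm b$ and $\pm a\pm3b$. For $a,b\ge0$, the function $\Delta$ equals $6b-2a$, $4b$ or $2a-2b$ according as $a\le b$, $b\le a\le3b$ or $3b\le a$. ∎

**Corollary 2.2.** *The spaces $A_n$ are finite-dimensional, vanish for $n<0$, and $A_0=\mathbb C$. The even and odd parts of $\mathfrak s$ are the following $\check G$-modules.*

| $G$ | even | odd |
|---|---|---|
| $A,D,E$ | $\check{\mathfrak g}$ | $\check{\mathfrak g}$ |
| $B_n$ | $\check{\mathfrak g}\oplus\check{\mathfrak g}$ | $\wedge^2_0\mathbb C^{2n}$ |
| $C_n$ | $\check{\mathfrak g}\oplus\check{\mathfrak g}\oplus\mathbb C$ | $\mathbb C^{2n+1}\oplus\mathbb C^{2n+1}$ |
| $F_4$ | $\check{\mathfrak g}\oplus\check{\mathfrak g}$ | $\mathbb C^{26}$ |
| $G_2$ | $\check{\mathfrak g}\oplus\mathbb C^7$ | $\mathbb C^7\oplus\check{\mathfrak g}$ |

*The support of every nonzero odd submodule spans $\mathfrak t_K$.*

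*Proof.* The first assertions follow from (1), (2) and the positivity of $\Delta$. In degree two, the term $\mu=0$ of (2) gives $\check{\mathfrak g}\oplus H^2_K(\mathrm{pt})$. The function $\Delta$ is even on $\Lambda_K\cap Q^\vee$. So the only other contributions to $\mathfrak s$ are one copy of $V_\mu$ for each $\mu$ in Lemma 2.1. The $W_K$-orbit of each odd element in that lemma spans $\mathfrak t_K$. ∎

## 3. The algebra of symmetries

In this section, we determine the bracket on $\mathfrak s$ and show that its group has an open orbit on $M$.

### 3.1. An intersection number

The first odd entry in each row of Lemma 2.1 is the coroot $\beta^\vee$ of a long root $\beta$ with $\mathfrak g_\beta\subset\mathfrak p$. Grade $\mathfrak g=\bigoplus_{|j|\le2}\mathfrak g_j$ by $\beta^\vee$. The bracket $\mathfrak g_1\times\mathfrak g_1\to\mathfrak g_2=\mathfrak g_\beta$ is a symplectic form, for which both $\mathfrak k_1$ and $\mathfrak p_1$ are isotropic. These two spaces therefore have the same dimension, and $\Delta(\beta^\vee)=2$.

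Since $\mathfrak k_2=0$, the cocharacters $\pm\beta^\vee$ are minuscule for $K$. Hence the orbits $Y_\pm=K\cdot t^{\pm\beta^\vee}$ are closed. Put $V=V_{\beta^\vee}$, a self-dual module. Both $Y_\pm$ lie in the open orbit $\mathrm{Gr}_G^{\beta^\vee}$ of the support of $S_V$, so they have fundamental classes
$$y_\pm\in A_2(V).$$
Outside type $C$ we have $y_+=y_-$. Pairing the two classes by the invariant form on $V$ gives a quadratic polynomial
$$f=(y_+,y_-)\in R_4.$$

**Lemma 3.1.** *We have $f(\beta^\vee)\ne0$.*

*Proof.* Let $N$ be the normal bundle of $Y=Y_+$ in $\mathrm{Gr}_G^{\beta^\vee}$, and let $e$ denote the equivariant Euler class. We first show that
$$f=c\int_Ye(N)\quad\text{for some constant }c\ne0.\tag{4}$$
By localization, $y_\pm=\sum_\mu[t^{\pm\mu}]/e(T_{t^{\pm\mu}}Y_\pm)$, where $\mu$ runs over $W_K\beta^\vee$.

The evaluation map from $S_V*S_V$ to the unit object restricts a class to the fiber of the convolution map over the base point, and then integrates it. The product $[t^\mu]\cdot[t^{-\mu'}]$ is the class of a smooth point of the convolution variety, and this point lies in that fiber only if $\mu=\mu'$. In that case, the normal space to the fiber is $T_{t^{-\mu}}\mathrm{Gr}_G^{\beta^\vee}$, and the pairing is a fixed nonzero multiple of its Euler class. Replacing $\mu$ by $-\mu$ negates all tangent weights. So $f=c\sum_\mu e(N_{t^\mu})/e(T_{t^\mu}Y)$, which is (4).

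Next write $\mathfrak g_0=\mathbb C\beta^\vee\oplus\mathfrak l$, an orthogonal sum. For any involution of a reductive Lie algebra, $\dim\mathfrak p-\dim\mathfrak k$ is at most the rank, with equality exactly in the split case. Here $\dim\mathfrak p-\dim\mathfrak k=r$. Our description of $\mathfrak g_{\pm1}$ and $\mathfrak g_{\pm2}$ then gives
$$\dim(\mathfrak p\cap\mathfrak l)-\dim(\mathfrak k\cap\mathfrak l)=r-1.$$
Thus $\theta$ is split on $\mathfrak l$. Define $\Delta_{\mathfrak l}$ as we defined $\Delta$, using only the weights of $\mathfrak l$. By Lemma 2.1 and the obvious case of $\mathfrak{sl}_2$, we have $\Delta_{\mathfrak l}(\mu)>0$ unless $\mu$ is a multiple of $\beta^\vee$.

Now evaluate (4) at $\beta^\vee$, by localizing to the fixed locus of $\beta^\vee(\mathbb G_m)$ in $Y$. A weight $\chi$ of $\mathfrak p$ occurs $\max(\chi(\mu),0)$ times in $N_{t^\mu}$, and the weights of $\mathfrak k$ give $T_{t^\mu}Y$ in the same way. Let $Y'$ be the fixed component through $t^\mu$. The rank of the fixed part of $N|_{Y'}$ exceeds $\dim Y'$ by $\Delta_{\mathfrak l}(\mu)$. If this number is positive, the Euler class of the fixed part vanishes, and $Y'$ contributes nothing.

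There remain the isolated point $t^{\beta^\vee}$ and, if it lies in $Y$, the point $t^{-\beta^\vee}$. The first contributes a ratio of positive integers. The second contributes the same number, since $\operatorname{rank}N-\dim Y=2$ is even. ∎

### 3.2. A criterion for an open orbit

**Proposition 3.2.** *Let $\mathfrak s'\subset\mathfrak s$ be a semisimple subalgebra containing $\check{\mathfrak g}$ and a nonzero odd submodule. Then $A=\mathbb C[\Omega]$ as a graded Poisson algebra, where $\Omega$ is a finite connected cover of a nilpotent orbit of $\mathfrak s'$. The variety $\Omega$ is open in $M$, and its complement has codimension at least two.*

*Proof.* Each $A_n$ is finite-dimensional, so the simply connected group $S'$ with Lie algebra $\mathfrak s'$ acts on $A$. Choose a finitely generated, graded, $S'$-stable subalgebra $A'\subset A$ which contains $\mathfrak s'$ and has the same fraction field as $A$.

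An $S'$-invariant rational function lies in $\operatorname{Frac}R$ and commutes with a nonzero odd submodule. It is constant by Lemma 1.3 and Corollary 2.2. By Rosenlicht's theorem, $S'$ has an open orbit $\Omega$ in $\operatorname{Spec}A'$. The translates of any element of $A$ span a finite-dimensional space, so $A\subset\mathbb C[\Omega]$.

The Hamiltonian vector fields of the functions in $\mathfrak s'$ span the tangent spaces of $\Omega$. Hence the differentials of these functions span the cotangent spaces, and the moment map makes $\Omega$ a finite cover of a coadjoint orbit $\mathbb O$. The grading shows that $\mathbb O$ is stable under scaling, so it is nilpotent.

The boundary of $\mathbb O$ has codimension at least two in $\overline{\mathbb O}$. Therefore $\mathbb C[\Omega]$ is the integral closure of $\mathbb C[\overline{\mathbb O}]$ in $\operatorname{Frac}A$. Since $A$ is normal and contains $\mathbb C[\overline{\mathbb O}]$, we get $A=\mathbb C[\Omega]$. In particular, $M\to\overline{\mathbb O}$ is finite, and the preimage of $\mathbb O$ is $\Omega$. ∎

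### 3.3. Semisimplicity

**Lemma 3.3.** *The submodule $\mathfrak y\subset\mathfrak s$ spanned by $y_+$ and $y_-$ is not contained in the radical of $\mathfrak s$.*

*Proof.* Suppose that it is. Since $\mathfrak y=[\check{\mathfrak g},\mathfrak y]$, it generates a nilpotent subalgebra $\mathfrak n$. Let $\mathfrak n=\mathfrak n^1\supset\mathfrak n^2\supset\cdots$ be its lower central series. We claim that $\mathfrak n^3=0$.

Outside type $G_2$, each of $y_\pm$ is irreducible and fills out its $\pi_1(K)$-degree in $\mathfrak s$. The space $[\mathfrak y,\mathfrak y]$ has $\pi_1(K)$-degree zero, so it preserves $y_\pm$. By nilpotence it maps $y_\pm$ into a proper submodule, which must be zero.

In type $G_2$, the even part of $\mathfrak n$ is zero or irreducible. The quotients $\mathfrak n^2/\mathfrak n^3$ and $\mathfrak n^4/\mathfrak n^5$ are both even, so one of them vanishes, and $\mathfrak n^4=0$. Thus $\mathfrak n^3$ is odd and commutes with $f$. As $f$ is not constant, Lemma 1.3 gives $\mathfrak n^3=0$. This proves the claim.

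So $\mathfrak z=[\mathfrak y,\mathfrak y]$ commutes with $\mathfrak y$. Let $y:M\to\mathfrak y^*$ and $z:M\to\mathfrak z^*$ be the natural maps. Since $f$ is quadratic in $y$, we have
$$\{f,y\}=B(z)\,y,\qquad\{f,z\}=0,$$
for an equivariant linear map $B:\mathfrak z^*\to\operatorname{End}(\mathfrak y^*)$.

The non-leading coefficients of the characteristic polynomial of $B(z)$ lie in $R$, have positive degree, and commute with $\mathfrak y$. They vanish by Lemma 1.3. Hence $B(z)$ is nilpotent, and some power of $\{f,\cdot\}$ kills $y_+$. But $\{f,\cdot\}$ multiplies the nonzero component $(y_+)_{\beta^\vee}$ by $\pm\partial_{\beta^\vee}f$. This polynomial takes the value $\pm2f(\beta^\vee)\ne0$ at $\beta^\vee$, a contradiction. ∎

We shall use a theorem of Brylinski and Kostant [BK]: *if $\Omega$ is a finite connected cover of a nilpotent orbit of a semisimple Lie algebra, then the Lie algebra $\mathbb C[\Omega]_2$ is semisimple.*

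**Proposition 3.4.** *We have $\mathfrak s=\mathfrak s_1\times\mathfrak s_2$ as in Theorem 0.1, with $\check{\mathfrak g}$ embedded diagonally. In types $A,D,E,G_2$, the automorphism $\varepsilon$ exchanges the two factors. In the other types, the odd part generates $\mathfrak s_1$.*

*Proof.* Choose a Levi subalgebra of $\mathfrak s$ stable under the reductive group $\check G\times\langle\varepsilon\rangle$. It contains $\check{\mathfrak g}$, and its odd part is nonzero by Lemma 3.3. By Proposition 3.2 and [BK], the algebra $A_2$ is semisimple. Hence $\mathfrak s=(A_2)^Z$ is reductive. Its center lies in $R$ and commutes with $\mathfrak y$, so it is zero. Thus $\mathfrak s$ is semisimple, and its even part is reductive.

The space $\operatorname{Hom}_{\check G}(\wedge^2\check{\mathfrak g},\check{\mathfrak g})$ is one-dimensional. Hence a Lie algebra containing $\check{\mathfrak g}$, and isomorphic to $\check{\mathfrak g}\oplus\check{\mathfrak g}$ as a module, has the form $\check{\mathfrak g}\otimes C$ for a two-dimensional unital commutative algebra $C$. If it is semisimple, it is $\check{\mathfrak g}\times\check{\mathfrak g}$. This settles types $A,D,E$.

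In types $B,C,F_4$, the same observation shows that the even part has derived algebra $\check{\mathfrak g}\times\check{\mathfrak g}$. Each of $y_\pm$ is irreducible under the diagonal, so only one factor acts on it. The factor is the same for both, since the Killing form makes them dual. Cartan's classification now identifies the ideal generated by the odd part with $\mathfrak{sl}_{2n}$, $\mathfrak{so}_{2n+3}$ or $\mathfrak e_6$. The remaining ideal is $\check{\mathfrak g}$.

In type $G_2$, the reductive algebra $\mathfrak g_2\oplus\mathbb C^7$ is $\mathfrak{so}_7$. Its only module restricting to $\mathfrak g_2\oplus\mathbb C^7$ is the adjoint module. Hence $\mathfrak s=\mathfrak{so}_7\times\mathfrak{so}_7$. ∎

## 4. Identification of the nilpotent cover

We now apply Proposition 3.2 with $\mathfrak s'=\mathfrak s$. It gives $A=\mathbb C[\Omega]$, where $\Omega$ covers a product $\mathbb O_1\times\mathbb O_2$ of nilpotent orbits $\mathbb O_i\subset\mathfrak s_i$. Both orbits are nonzero, since $\mathfrak s$ embeds in $A$. By Lemma 1.3,
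$$\dim\mathbb O_1+\dim\mathbb O_2=d=\dim\check{\mathfrak g}-r+2r_K.\tag{5}$$
Theorem 0.1 follows from the next two propositions.

### 4.1. The cover

**Proposition 4.1.** *The variety $\Omega$ is simply connected.*

*Proof.* Let $M^{reg}$ be the preimage under $\Phi$ of the regular locus of $\check{\mathfrak g}$, and let $\Sigma$ be a Kostant slice. The action map $\check G\times\Sigma\to\check{\mathfrak g}^{reg}$ is smooth and surjective. So is its base change $\check G\times\Phi^{-1}(\Sigma)\to M^{reg}$. By Proposition 1.1(3), the map $M^{reg}\to\mathfrak c$ is therefore smooth and surjective.

Its general fiber is $\check G/\check T'$, which is simply connected because $\check G$ is simply connected and $\check T'$ is connected. For a smooth surjection of smooth varieties with connected general fiber, the fundamental groups of the general fiber, the source and the base form a right exact sequence [Nor, Lemma 1.5]. Since $\mathfrak c$ is an affine space, $M^{reg}$ is simply connected.

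The smooth locus of $M$ contains $M^{reg}$ as a dense open subset, so it too is simply connected. Finally, $\Omega$ is obtained from the smooth locus by removing a closed subset of codimension at least two. ∎

Thus $A=\mathbb C[\widetilde{\mathbb O}_1]\otimes\mathbb C[\widetilde{\mathbb O}_2]$. In particular, $A$ is bigraded. We write $x_i:M\to\mathfrak s_i$ for the two moment maps.

### 4.2. The orbits

**Proposition 4.2.** *The orbits $\mathbb O_1,\mathbb O_2$ are those listed in Theorem 0.1.*

*Proof.* **Types $A,D,E$.** The automorphism $\varepsilon$ shows that $\mathbb O_1=\mathbb O_2=:\mathbb O$. By (5), we have $\dim\mathbb O=\dim\check U+r_K$, where $\check U$ is a maximal unipotent subgroup of $\check G$.

Write $P=\mathbb C[\widetilde{\mathbb O}]^{\check U}=\bigoplus_\lambda P_\lambda$. Let $\ell$ be the rank of its weight monoid, and let $c$ be the complexity of $\widetilde{\mathbb O}$. Then
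$$c+\ell=\dim P\ge\dim\mathbb O-\dim\check U=r_K.$$
A Chevalley involution preserves every nilpotent orbit, so the weight monoid is stable under $\lambda\mapsto\lambda^*$.

As a graded vector space, $R=A^{\check G}$ is isomorphic to the finitely generated domain $\bigoplus_\lambda P_\lambda\otimes P_{\lambda^*}$. This domain therefore has dimension $r_K$. On the other hand, its weights $\lambda$ span a lattice of rank $\ell$. The weight-zero part of its fraction field contains the Borel-invariant rational functions on both factors, and so has transcendence degree at least $2c$. Hence
$$r_K\ge2c+\ell\ge c+r_K,$$
and $c=0$. Thus $\mathbb O$ is spherical. By the classification in [Pan], every spherical nilpotent orbit lies in the closure of the model orbit. That orbit has dimension $\dim\check U+r_K$, so it equals $\mathbb O$.

**Type $G_2$.** By $\varepsilon$ and (5), both orbits have dimension $8$. The only such orbit in $\mathfrak{so}_7$ is the minimal one.

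**Type $F_4$.** Here $d=56$. The tables leave two possibilities for the pair of dimensions, namely $(40,16)$ and $(22,34)$. In the second case $\mathbb O_1$ is the minimal orbit of $\mathfrak e_6$, on which $F_4$ has an open orbit [BK]. But $f$ is a nonconstant $F_4$-invariant function on $\mathbb O_1$. So the dimensions are $(40,16)$, and these determine the orbits.

**Type $B_n$.** By (2) and the proof of Lemma 2.1, the space $A_1$ is the standard module $\mathbb C^{2n}$, and it is fixed by $\varepsilon$. By parity, it commutes with $\mathfrak y$, and hence with $\mathfrak s_1$. So $\mathrm{Sym}^2A_1\subset\mathfrak s$ is the factor $\mathfrak s_2$. This means that $x_2$ has rank at most one, and $\mathbb O_2$ is minimal. By (5), we get $\dim\mathbb O_1=2n^2$.

Write $x_1=x+y$, with $x\in\mathfrak{sp}_{2n}$ and $y\in\wedge^2_0\mathbb C^{2n}$. The only odd $\mu$ contributing to $A(\check{\mathfrak g})$ in (2) is $e_1+f_1$. The corresponding polynomial $m_\lambda^{\mu^+}(u)$ is $u$, since $\lambda-\mu^+$ is a simple root. Thus the odd part of $A_4(\check{\mathfrak g})$ is one-dimensional.

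This space contains $xy+yx$ and $x_2y+yx_2$, which have different bidegrees. The second is nonzero, because $x_2$ and $y$ vary independently and their values span their respective modules. Therefore $xy+yx=0$. This is the $\mathfrak{sp}_{2n}$-component of $x_1^2$. The entries of $x_1^2$ span a quotient of the irreducible $\mathfrak s_1$-module $\mathfrak{sl}_{2n}$, so they all vanish. The only square-zero orbit of dimension $2n^2$ is $(2^n)$.

**Type $C_n$.** Write $\mathbb C^{2n+3}=\mathbb C^{2n+1}\oplus\langle w,w'\rangle$, with $w,w'$ a hyperbolic pair. The components of $x_1w$ and $x_1w'$ in $\mathbb C^{2n+1}$ are nonzero multiples of $y_+$ and $y_-$. The invariant $(y_+,y_+)$ has nonzero $\pi_1(K)$-degree, so it vanishes. Hence $(x_1^2w,w)=0$. The traceless symmetric matrices form an irreducible $\mathfrak s_1$-module, and it follows that $x_1^2=0$.

Let $V'=\mathrm{Sym}^2_0\mathbb C^{2n+1}$. In $\pi_1(K)$-degree zero, only $\mu=0$ and $\mu=e_1-e_n$ contribute to $A(V')$. Each contributes one dimension to $A_4(V')$. For the first, this is because $V'$ occurs once in $\mathrm{Sym}^2\check{\mathfrak g}$ and not in lower degree. For the second, it is because $m_\lambda^{\mu^+}(u)=u$.

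Let $x$ be the $\mathfrak{so}_{2n+1}$-block of $x_1$. The two-dimensional space just found contains the traceless parts of
$$x^2,\qquad xx_2+x_2x,\qquad x_2^2,$$
which have three different bidegrees. Since $x_1^2=0$, the first is a nonzero multiple of the Cartan product of $y_+$ and $y_-$. It is nonzero because $A$ is a domain. The second is nonzero because $x$ and $x_2$ vary independently. So the third vanishes, and $x_2^2=0$.

For odd $m$, the square-zero orbits in $\mathfrak{so}_m$ are $(2^{2k},1^{m-4k})$, of strictly increasing dimensions $2k(m-2k-1)$. The largest dimensions for $m=2n+3$ and $m=2n+1$ add up to $2n^2+2n=d$. By (5), both orbits are therefore the largest ones. ∎

This completes the proof of Theorem 0.1.

## 5. Periods, sheaves and invariants

### 5.1. Proof of Theorem 0.3

Let $\varpi$ be a uniformizer of $F$. For $\mu\in\Lambda_K^+$, we have
$$\operatorname{vol}\big(K(\mathfrak o)\varpi^\mu K(\mathfrak o)\big)=q^{\langle2\rho_K,\mu\rangle}\,\zeta_{K_\mu}/\zeta_K,\qquad\zeta_{K_\mu}=P_{K_\mu}(q^{-1/2}).$$
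Since $\pi$ is tempered, the integral of $|\varphi_\pi|$ over this double coset is at most $q^{-\Delta(\mu)/2}$ times a polynomial in $|\mu|$. Lemma 2.1 therefore gives absolute convergence.

For dominant $\nu$, comparison of (1) with Macdonald's formula for the spherical function [Mac] gives
$$\sum_\lambda m_\lambda^\nu(q^{-1})\operatorname{tr}(t_\pi\mid V_\lambda)=q^{\langle\rho,\nu\rangle}\,\varphi_\pi(\varpi^\nu)\,\frac{L(1,\pi,\mathrm{Ad})}{\zeta_G}.$$
Put $v=q^{-1/2}$ in (2), multiply by $\operatorname{tr}(t_\pi\mid V_\lambda)$, and sum over $\lambda$. The series (2) is unchanged when $V_\lambda$ is replaced by its dual. All sums converge absolutely, since $\dim A_n$ grows polynomially. We obtain
$$\sum_n\operatorname{tr}(t_\pi\mid A_n)\,q^{-n/2}=\frac{\zeta_K}{\zeta_G}\,L(1,\pi,\mathrm{Ad})\int_{K(F)}\varphi_\pi(k)\,dk.$$
By Theorem 0.1, the left side is $L(\pi,\mathbb O_1)L(\pi,\mathbb O_2)$. ∎

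*Example 5.1.* For $\mathrm{SO}_3\backslash\mathrm{PGL}_3$, let $\vartheta$ be the highest root of $\mathrm{SL}_3$. The model orbit is the minimal one, and the formula reads
$$\int_{\mathrm{SO}_3(F)}\varphi_\pi(k)\,dk=\frac{\big(\sum_{j\ge0}q^{-j}\operatorname{tr}(t_\pi\mid V_{j\vartheta})\big)^2}{(1-q^{-3})\,L(1,\pi,\mathrm{Ad})}.$$

### 5.2. Proof of Theorem 0.4

The group $G_{sc}^\theta$ is connected. Its affine Grassmannian is the intersection of $\mathrm{Gr}_K$ with the neutral component of $\mathrm{Gr}_G$. For a representation $V$ of $\check G/Z$, base change therefore gives $\operatorname{Ext}^*(\delta,\delta*S_V)=A(V)$, and composition corresponds to convolution [BZSV, §8.1].

Thus the $\check G/Z$-equivariant dg algebra
$$\mathcal A=\bigoplus_V\operatorname{RHom}(\delta,\delta*S_V)\otimes V^*,$$
where $V$ runs over the irreducible representations of $\check G/Z$, has cohomology $A^Z$. Since $\mathcal D$ is generated by the objects $\delta*S_V$, it is the category of equivariant perfect $\mathcal A$-modules. Chen, Nadler and Yi proved that $\mathcal A$ is formal for every symmetric space [CY, CN]. Theorem 0.1 now gives the result. ∎

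### 5.3. A Chevalley restriction theorem

Theorem 0.1 may also be read as a statement about nilpotent orbits. Combining it with Lemmas 1.2 and 1.3 gives the following.

**Corollary 5.2.** *The quotient of $\mathcal M(\mathbb O_1)\times\mathcal M(\mathbb O_2)$ by $\check G$ is $\mathfrak t_K/W_K$. The quotient map is flat, and its general fiber is $\check G/\check T'$.*

For instance, the invariants of a pair of elements of the model orbit of $E_8$ form a polynomial ring whose generators have the degrees $2,4,6,8,8,10,12,14$ of the Weyl group of type $D_8$.

## References

[BF] R. Bezrukavnikov, M. Finkelberg, *Equivariant Satake category and Kostant–Whittaker reduction*, Mosc. Math. J. 8 (2008).

[BFM] R. Bezrukavnikov, M. Finkelberg, I. Mirković, *Equivariant homology and K-theory of affine Grassmannians and Toda lattices*, Compos. Math. 141 (2005).

[BFN] A. Braverman, M. Finkelberg, H. Nakajima, *Ring objects in the equivariant derived Satake category from Coulomb branches*, Adv. Theor. Math. Phys. 23 (2019).

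[BK] R. Brylinski, B. Kostant, *Nilpotent orbits, normality, and Hamiltonian group actions*, J. Amer. Math. Soc. 7 (1994).

[BZSV] D. Ben-Zvi, Y. Sakellaridis, A. Venkatesh, *Relative Langlands duality*, arXiv:2409.04677.

[CDMN] T.-H. Chen, S. Devalapurkar, M. Macerato, D. Nadler, *Relative Langlands duality for linear periods*, arXiv:2610.31771.

[CHZ] S. Cremonesi, A. Hanany, A. Zaffaroni, *Monopole operators and Hilbert series of Coulomb branches of 3d N=4 gauge theories*, JHEP (2014).

[CM] D. Collingwood, W. McGovern, *Nilpotent orbits in semisimple Lie algebras*, Van Nostrand Reinhold, 1993.

[CMNO] T.-H. Chen, M. Macerato, D. Nadler, J. O'Brien, *Quaternionic Satake equivalence*, arXiv:2207.04078.

[CN] T.-H. Chen, D. Nadler, *Real groups, symmetric varieties and Langlands duality*, arXiv:2403.13995.

[CO] T.-H. Chen, J. O'Brien, *Lorentzian and Octonionic Satake equivalence*, arXiv:2409.03969.

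[CY] T.-H. Chen, L. Yi, *Singularities of orbit closures in loop spaces of symmetric varieties*, arXiv:2310.20006.

[Gin] V. Ginzburg, *Pointwise purity, derived Satake, and Symplectic duality*, arXiv:2508.15958.

[GW] D. Gaiotto, E. Witten, *S-duality of boundary conditions in N=4 super Yang–Mills theory*, Adv. Theor. Math. Phys. 13 (2009).

[HL] T. Hameister, S. Leslie, *Relative Hitchin fibrations and endoscopy for unitary Friedberg–Jacquet varieties*, arXiv:2610.30366.

[Jac] H. Jacquet, *Représentations distinguées pour le groupe orthogonal*, C. R. Acad. Sci. Paris 312 (1991).

[Kat] S. Kato, *Spherical functions and a q-analogue of Kostant's weight multiplicity formula*, Invent. Math. 66 (1982).

[Les1] S. Leslie, *An analogue of the Grothendieck–Springer resolution for symmetric spaces*, arXiv:1904.09217.

[Les2] S. Leslie, *The endoscopic fundamental lemma for unitary Friedberg–Jacquet periods*, arXiv:1911.07907.

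[Les3] S. Leslie, *Symmetric varieties for endoscopic groups*, arXiv:2401.09156.

[Lus] G. Lusztig, *Singularities, character formulas, and a q-analog of weight multiplicities*, Astérisque 101–102 (1983).

[Mac] I. G. Macdonald, *Spherical functions on a group of p-adic type*, Ramanujan Institute, 1971.

[Nor] M. Nori, *Zariski's conjecture and related problems*, Ann. Sci. École Norm. Sup. 16 (1983).

[Pan] D. Panyushev, *Complexity and nilpotent orbits*, Manuscripta Math. 83 (1994).

[YZ] Z. Yun, X. Zhu, *Integral homology of loop groups via Langlands dual groups*, Represent. Theory 15 (2011).
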